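\documentclass[11pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,geometry}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{example}[proposition]{Example}

\newcommand{\Sn}{\mathfrak{S}_n}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Err}{\mathcal{E}}
\newcommand{\st}[1]{^{\langle #1\rangle}}

\title[Dimensions of modular representations]{On the dimensions of the irreducible modular representations of symmetric and alternating groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give an asymptotic analogue of the hook-length formula in characteristic $p$. To a $p$-regular partition $\lambda$ of $n$ we attach an explicit number $\delta_p(\lambda)$, by means of an iterated $p$-quotient. We prove, with an error term which is uniform over all $p$-regular partitions, that the dimension of $D^\lambda$ is approximately $e^{-\delta_p(\lambda)}$ times that of the Specht module. The error is a factor $e^{o(n)}$ whenever $\lambda$ has $o(\sqrt n)$ rows. As a consequence, we determine the logarithm of the degree of every irreducible Brauer character of the symmetric and alternating groups up to a factor $1+o(1)$.
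\end{abstract}

\maketitle

\section{Introduction}

The complex irreducible representations $S^\lambda$ of the symmetric group $\Sn$ are labelled by the partitions $\lambda$ of $n$, and their dimensions $f^\lambda$ are given by the hook-length formula. Now fix a prime $p$ and an algebraically closed field of characteristic $p$. The irreducible representations $D^\lambda$ of $\Sn$ over this field are labelled by the $p$-regular partitions. We have $D^\lambda\otimes\mathrm{sgn}\simeq D^{m(\lambda)}$, where $m$ is the Mullineux map (\cite{FK}), which is the identity if $p=2$. The restriction of $D^\lambda$ to $A_n$ is either irreducible or the sum of two irreducible modules of equal dimension. For odd $p$, the second case corresponds to the self-Mullineux partitions, for which A.~Bernal gave an explicit parametrization in \cite{Ber}.

Once the irreducible modules are labelled, the first thing one would like to know is their dimension. It can be expressed through the $p$-canonical basis (\cite{RW}), but the results of G.~Williamson in \cite{Wil} leave little hope for an exact formula in elementary terms. Such formulas exist for special families, for example for two-row partitions (K.~Erdmann, \cite{Erd}) and for completely splittable modules (O.~Mathieu, \cite{Mat}). In \cite{Jam}, G.~James found the asymptotic behaviour of $\dim D^\lambda$ when only the first row of $\lambda$ grows. General lower bounds were proved by R.~Guralnick, M.~Larsen and P.~H.~Tiep in \cite{GLT}, and improved by A.~Kleshchev, L.~Morotti and P.~H.~Tiep in \cite{KMT}. These bounds are at most exponential in $n$, and they do not give the order of growth of $\dim D^\lambda$ in general.

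In this work we solve the dimension problem asymptotically. Writing $l(\lambda)$ for the number of rows of $\lambda$, we prove that
\begin{equation}\label{eq:main}
\log\dim D^\lambda=\log f^\lambda-\delta_p(\lambda)+O\Big(n\,\big(l(\lambda)^2/n\big)^{a}\Big)
\end{equation}
for every $p$-regular partition $\lambda$ of $n$. Here $a>0$ is an absolute constant, and the implied constant depends only on $p$. The correction term is a finite sum
\begin{equation}\label{eq:delta}
\delta_p(\lambda)=\sum_{d\geq1}\ \sum_{w=w_1\cdots w_d}p^d\,|\lambda[w]|\,
\log\frac{w_d\sin(\pi/p^d)}{\sin(\pi w_d/p^d)}
\end{equation}
over words in the letters $1,\ldots,p$ with $w_1\neq p$. The partitions $\lambda[w]$ are computed from $\lambda$ by adding conormal nodes and taking $p$-quotients. No decomposition number enters their definition.

A $p$-regular partition has $O(\sqrt n)$ rows, and the error in \eqref{eq:main} is $o(n)$ as soon as $l(\lambda)=o(\sqrt n)$. This covers all irreducible modules of dimension $(n!)^{o(1)}$. When $l(\lambda)$ is of order $\sqrt n$, the error is $O(n)$ and we do not identify the linear term, but then $\log\dim D^\lambda$ is of order $n\log n$. After treating separately the partitions with a very long first row, we obtain $\log\dim D$ up to a factor $1+o(1)$ for \emph{every} irreducible module $D$ of $\Sn$ or $A_n$ (Theorem~\ref{th:all}).

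The proof moves $D^\lambda$ along the crystal towards a Rouquier block. There, the results of J.~Chuang and K.~M.~Tan \cite{CT}, B.~Leclerc and H.~Miyachi \cite{LM} and W.~Turner \cite{Tur} express irreducible characters through those of Schur algebras of degree at most $n/p$. We show that the process stabilizes after $O(l(\lambda)^2)$ nodes have been added, and that an exact product formula holds from then on. This formula can be iterated, and at each iteration the unknown characters matter less. Passing to a Rouquier block by reflections is an idea from \cite{CR}. Our stable characters are close in spirit to the extremal vectors of \cite{Kas} and to the imaginary modules of \cite{KM}. The products of sine ratios which appear also occur as Frobenius--Perron dimensions in the higher Verlinde categories of \cite{BEO}, but we do not use these categories.

Section~\ref{sec:prel} collects the known results that we need. In Section~\ref{sec:main} we define the partitions $\lambda[w]$ and prove \eqref{eq:main}. Section~\ref{sec:all} deduces the result for all irreducible modules. Some estimates on entire functions are proved in Appendix~\ref{app}.

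\section{Preliminaries: simple characters and the abacus}\label{sec:prel}

Throughout, $C$ and all implied constants depend only on $p$.

The \emph{residue} of a node $(a,b)$ is $b-a \bmod p$. List the addable and removable nodes of residue $i$ of a partition from top to bottom, and repeatedly delete an addable node together with a removable node which immediately follows it. The removable nodes which remain are called \emph{normal}, and the addable ones \emph{conormal}. A \emph{block} is the set of partitions with given size and $p$-core. We use the same word for the span of the corresponding Schur functions.

\subsection{Simple characters}
Let $\Lambda$ be the ring of symmetric functions over $\R$. We use the notation $s_\lambda$, $h_k$, $e_k$, $\omega$ of \cite{Mac}, and $f^\perp$ is the adjoint of multiplication by $f$. Let $L(\lambda')$ be the simple polynomial module of highest weight $\lambda'$ for a general linear group of large rank, and put
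\[
L_\lambda=\omega(\operatorname{ch}L(\lambda')).
\]
Then $s_\lambda=\sum_\mu d_{\lambda\mu}L_\mu$, where the $d_{\lambda\mu}$ are non-negative integers and $d_{\lambda\lambda}=1$. Only partitions $\mu\trianglerighteq\lambda$ in the block of $\lambda$ occur. If $\mu$ is $p$-regular, then $d_{\lambda\mu}=[S^\lambda:D^\mu]$, and $\dim D^\mu$ is the multiplicity of the weight $(1,\ldots,1)$ in $L(\mu')$ (\cite[Chapter 6]{Gr}).

We write $f\leq g$ if $g-f$ is a non-negative combination of the $L_\lambda$. For operators, $A\leq B$ means that $AL_\lambda\leq BL_\lambda$ for all $\lambda$. The product and the coproduct of $\Lambda$ have non-negative structure constants in the basis $(L_\lambda)$, since they come from tensor products and from restriction to Levi subgroups. Hence $f^\perp\geq0$ whenever $\langle f,L_\lambda\rangle\geq0$ for all $\lambda$. This applies to $f=e_\alpha$, for which these scalar products are weight multiplicities, and therefore also to each block component of $e_\alpha$.

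For a real power series $H(u)$ with $H(0)=1$, let $\rho_H:\Lambda\to\R$ be the homomorphism such that $\sum_k\rho_H(h_k)u^k=H(u)$. We use two cases.
\begin{itemize}
\item If $H=e^u$, then $\rho_H(L_\lambda)=\dim D^\lambda/|\lambda|!$ for $p$-regular $\lambda$, and $\rho_H(L_\lambda)=0$ otherwise.
\item If $H=\prod_j(1+\beta_ju)$, then $\rho_H(L_\lambda)$ is the value of $\operatorname{ch}L(\lambda')$ at $(\beta_1,\beta_2,\ldots)$.
\end{itemize}

Let $E_i$ (respectively $F_i$) send $s_\lambda$ to the sum of the $s_\mu$ obtained by removing (respectively adding) a node of residue $i$. Their divided powers are $E_i^{(k)}$ and $F_i^{(k)}$. Taking block components in the Pieri rule gives
\begin{equation}\label{eq:pieri}
0\leq F_i^{(k)}\leq h_k,\qquad 0\leq E_i^{(k)}\leq e_k^\perp,\qquad E_i^{(k)}\leq (e_1^\perp)^k/k!.
\end{equation}
The next proposition is part of the modular branching rules (\cite{BK}; see also \cite[Theorem 5.16]{HY} and \cite[Proposition 5.20]{CR}).

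\begin{proposition}\label{prop:crystal}
Let $\lambda$ be $p$-regular, with $\varphi$ conormal nodes of residue $i$, and let $\mu$ be obtained by adding all of them. Then $\mu$ is $p$-regular, $F_i^{\varphi+1}L_\lambda=0$, the element $F_i^{(\varphi)}L_\lambda$ is a positive integer multiple of $L_\mu$, and $L_\lambda\leq E_i^{(\varphi)}L_\mu$.
\end{proposition}

\begin{lemma}\label{lem:core}
Let $\gamma$ be a $p$-core of size $k$. Then $0\leq s_\gamma^\perp\leq e_{\gamma'}^\perp$ and $f^\gamma s_\gamma^\perp\leq(e_1^\perp)^k$. If $s_\gamma^\perp L_\mu\neq0$, then $L_\mu\leq s_\gamma\cdot s_\gamma^\perp L_\mu$.
\end{lemma}

\begin{proof}
The elements $s_\gamma$ and $f^\gamma s_\gamma$ are block components of $e_{\gamma'}$ and $e_1^k$, which gives the first assertions. The module $L(\gamma')$ is simple and projective in the polynomial category, and is alone in its block. So the restriction of $L(\mu')$ to a product of two large general linear groups has a direct summand $L(\gamma')\boxtimes M$, where $\omega(\operatorname{ch}M)=s_\gamma^\perp L_\mu$. This restriction is adjoint to the tensor product (\cite[proof of Theorem 1.7]{FFSS}). Hence, if $M\neq0$, then $L(\mu')$ is a quotient of $L(\gamma')\otimes M$.
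\end{proof}

\subsection{The abacus}
A partition $\lambda$ has \emph{beads} at the integers $\lambda_a-a$, for $a\geq1$. For $1\leq r\leq p$, \emph{runner} $r$ is the set of integers $pk-r$, and $k$ is the \emph{level} of $pk-r$. The beads on runner $r$ define the component $\lambda^{(r)}$ of the $p$-quotient of $\lambda$. The \emph{weight} of $\lambda$ is $\sum_r|\lambda^{(r)}|$.

Identify $s_\lambda$ with $v_{\lambda_1-1}\wedge v_{\lambda_2-2}\wedge\cdots$. Let $N$ be a positive multiple of $p$. The span $\Lambda_N$ of the $s_\lambda$ with $l(\lambda)\leq N$ is then $\bigwedge^NV$, where $V$ has basis $(v_x)_{x\geq-N}$ and we put $v_x=0$ for $x<-N$. Matrices of size $p$ over $\R[[z]]$ act on $V$: the matrix with a single entry $z^j$, in position $(s,r)$, sends $v_{pk-r}$ to $v_{p(k-j)-s}$. For $j\geq1$ we denote by $X_{sr}^j$ the action of this matrix on wedges as a derivation. It does not depend on $N$, so it is an operator on $\Lambda$.

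Sorting the factors of a wedge by runner, and normalizing so that the core is sent to $1$, defines on each block an isometry
\[
q(s_\lambda)=\pm\, s_{\lambda^{(1)}}(Y_1)\cdots s_{\lambda^{(p)}}(Y_p)
\]
into the symmetric functions in $p$ alphabets.

Let $\sigma_i$ be the permutation of $\Z$ which exchanges $x-1$ and $x$ for all $x\equiv i \pmod p$. Its lift $\dot\sigma_i=\exp(E_i)\exp(-F_i)\exp(E_i)$ acts on wedges through $v_x\mapsto v_{x-1}$ and $v_{x-1}\mapsto-v_x$, for $x\equiv i$.

\subsection{Rouquier blocks}
We call a block of weight $b$ a \emph{Rouquier block} if runner $r$ has more than $2b$ beads in excess of runner $r+1$, for all $r<p$. This is stronger than the usual condition. In such a block, moving a bead by one level on runner $r$ makes it pass exactly $r-1$ beads. So the sign in $q(s_\lambda)$ is $\prod_r(-1)^{(r-1)|\lambda^{(r)}|}$. Moreover, $\lambda$ is $p$-regular if and only if $\lambda^{(p)}=\emptyset$, that is, if and only if $\lambda$ has as many rows as its core.

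We use plethystic notation and put $P_\mu=\sum_\lambda d_{\lambda\mu}s_\lambda$, so that $(P_\mu)$ is the basis dual to $(L_\mu)$. In a Rouquier block, the decomposition matrix of $\Sn$ is the product of the Littlewood--Richardson matrix of \cite{CT,LM} and of the matrix $\big(\prod_{r<p}d_{\nu^{(r)}\mu^{(r)}}\big)_{\nu,\mu}$. This holds in every weight, by \cite[Theorem 132]{Tur}. In our notation it says that, for $p$-regular $\mu$,
\begin{equation}\label{eq:turner}
q(P_\mu)=\prod_{r<p}(-1)^{(r-1)|\mu^{(r)}|}\,P_{\mu^{(r)}}[Y_r-Y_{r+1}].
\end{equation}
For a tuple of partitions $\kappa=(\kappa^1,\ldots,\kappa^{p-1})$, set
\[
\Omega(\kappa)=\prod_{r<p}(-1)^{(r-1)|\kappa^r|}\,L_{\kappa^r}[Y_1+\cdots+Y_r].
\]
These elements are linearly independent.

\begin{lemma}\label{lem:rock}
If $\mu$ is $p$-regular and lies in a Rouquier block, then $q(L_\mu)=\Omega(\mu^{(1)},\ldots,\mu^{(p-1)})$, and $X_{sr}^jL_\mu=0$ for all $s<r$ and $j\geq1$.
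\end{lemma}

\begin{proof}
A partition dominating $\mu$ has no more rows than $\mu$. Hence $L_\mu$ lies in the span of the $p$-regular $s_\lambda$ of the block. By unitriangularity, it is characterized in this span by its scalar products with the $p$-regular $P_\nu$. Now $\Omega$ does not involve $Y_p$, and the vectors $Y_1+\cdots+Y_r$ ($r<p$) are dual to the vectors $Y_r-Y_{r+1}$. So $\Omega(\mu^{(1)},\ldots,\mu^{(p-1)})$ has the required scalar products with the elements \eqref{eq:turner}. Finally, in such a block $X_{sr}^j$ can only move a bead to an occupied position.
\end{proof}

\section{From $p$-regular partitions to dimensions}\label{sec:main}

\subsection{The iterated quotient}
Let $\tau$ be the permutation of $\Z$ which shifts runner $r$ by $p+1-2r$ levels. It belongs to the affine symmetric group generated by the $\sigma_i$. Fix once and for all a reduced expression $\tau=\sigma_{i_M}\cdots\sigma_{i_1}$, and extend the sequence $(i_t)$ with period $M$.

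Let $\lambda$ be $p$-regular. Put $\lambda\st0=\lambda$, and let $\lambda\st t$ be obtained from $\lambda\st{t-1}$ by adding all its conormal nodes of residue $i_t$.

\begin{proposition}\label{prop:stable}
For all large $k$, the partition $\lambda\st{kM}$ lies in a Rouquier block, and its $p$-quotient $(\lambda[1],\ldots,\lambda[p-1],\emptyset)$ does not depend on $k$. Moreover, let $N\geq l(\lambda)$ be a positive multiple of $p$ and let $\mu=\lambda\st{NM}$. Then
\begin{enumerate}
\item $X_{sr}^jL_\mu=0$ for all $s<r$ and $j\geq1$;
\item $q(L_\mu)=\pm\,\Omega(\lambda[1],\ldots,\lambda[p-1])$;
\item $l(\lambda[r])\leq N$ for all $r$, and $|\lambda|-CN^2\leq p\sum_r|\lambda[r]|\leq|\lambda|$.
\end{enumerate}
\end{proposition}

The proof is given in Section~\ref{subsec:stable}.

\begin{definition}\label{def:tree}
Any partition $\lambda$ is, in a unique way, the union of the parts of a $p$-regular partition $\lambda^\circ$ and of $p$ copies of another partition, which we call $\lambda[p]$. For $r<p$ put $\lambda[r]=\lambda^\circ[r]$.

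A \emph{word} is a sequence $w=w_1\cdots w_d$ in $\{1,\ldots,p\}$ with $w_1\neq p$, and $|w|=d$. For $p$-regular $\lambda$, the \emph{iterated quotient} of $\lambda$ is the family $\lambda[w]=\lambda[w_1][w_2]\cdots[w_d]$. The number $\delta_p(\lambda)$ is defined by \eqref{eq:delta}.
\end{definition}

Part (3) of Proposition~\ref{prop:stable} extends at once to arbitrary partitions, with $1\leq r\leq p$. In particular
\begin{equation}\label{eq:mass}
\sum_{|w|=d}p^d\,|\lambda[w]|\leq|\lambda|\qquad\text{for all }d,
\end{equation}
so the sum \eqref{eq:delta} is finite. Our main result is the following.

\begin{theorem}\label{th:main}
There is an absolute constant $a>0$ such that, for every $n\geq1$ and every $p$-regular partition $\lambda$ of $n$,
\[
\big|\log\dim D^\lambda-\log f^\lambda+\delta_p(\lambda)\big|\leq C\,n\,\big(l(\lambda)^2/n\big)^a .
\]
\end{theorem}

\begin{example}\label{ex:two}
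Let $p=2$, so that $(i_t)=(0,1,0,1,\ldots)$. Let $\lambda=(N,N-1,\ldots,1)+2\kappa$ with $l(\kappa)\leq N$. All addable nodes of $\lambda$ have one residue, and all removable nodes have the other. Each step, except possibly the first, replaces $N$ by $N+1$. Hence $\lambda[1]=\kappa$. Similarly $(k)[1]=(\lfloor k/2\rfloor)$.

For $\lambda=(2k+2,2k+1)$ we get $\lambda[1]=(k,k)$ and $\lambda[12]=(k)$, so $\delta_2(\lambda)=4k\log\sqrt2$. The theorem gives $\dim D^\lambda=2^{n/2+o(n)}$, as expected for the basic spin module. For $\lambda=(2k+3,2k+2,2k+1)$ we again get $\delta_2(\lambda)=4k\log\sqrt2$, and $\dim D^\lambda=(3/\sqrt[3]{2})^{\,n+o(n)}$.
\end{example}

\begin{corollary}
If $l(\lambda)=o(\sqrt n)$, then
\[
\dim D^\lambda\geq\Big(\frac{p\sin(\pi/p)}{\pi(p-1)}-o(1)\Big)^nf^\lambda.
\]
For $p=2$ the constant is $2/\pi$, and it is best possible.
\end{corollary}

\begin{proof}
The logarithm in \eqref{eq:delta} increases with $w_d$. Replace $w_d$ by $p-1$ for $d=1$ and by $p$ for $d\geq2$, and use \eqref{eq:mass}. The resulting sum telescopes, and gives the inequality. For $p=2$, take $N=2^j$ and $\kappa=(k^N)$ in Example~\ref{ex:two}. As $k\to\infty$, the number $e^{-\delta_2(\lambda)/n}$ tends to $\prod_{d=2}^{j+1}\cos(\pi/2^d)$. This product tends to $2/\pi$ as $j\to\infty$.
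\end{proof}

\subsection{Stabilization}\label{subsec:stable}
If $A$ is a locally nilpotent operator and $y\neq0$, we write $A^{\max}y$ for the last non-zero vector among $y,Ay,A^2y,\ldots$.

\begin{proof}[Proof of Proposition~\ref{prop:stable}]
Put $\dot\tau_t=\dot\sigma_{i_t}\cdots\dot\sigma_{i_1}$, $\dot\tau=\dot\tau_M$ and $X_t=\dot\tau_{t-1}^{-1}E_{i_t}\dot\tau_{t-1}$. Up to translation by $p$, the inversions of $\tau^k$ are the pairs $(-pj-s,-r)$ with $s<r$ and $1\leq j\leq2k(r-s)$. Their number is proportional to $k$, so the periodic word $(i_t)$ is reduced. The letters of a reduced word correspond to its inversions. Hence, up to signs and order, $X_1,\ldots,X_{kM}$ are the operators
\begin{equation}\label{eq:inv}
X_{sr}^j,\qquad s<r,\quad 1\leq j\leq 2k(r-s).
\end{equation}
Inversion sets are transitive, so the span $\mathfrak n_t$ of $X_1,\ldots,X_t$ is a nilpotent Lie algebra. Its subalgebra $\mathfrak n_{t-1}$ has codimension one, and is therefore an ideal.

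Define $y_0=L_\lambda$ and $y_t=X_t^{\max}y_{t-1}$. We have $L_\lambda\in\Lambda_N$, and the operators $X_t$ remove nodes. So each $y_t$ lies in $\Lambda_N$, in a single block, and has degree at most $|\lambda|$. Since $\mathfrak n_{t-1}$ is an ideal of $\mathfrak n_t$, induction gives $\mathfrak n_ty_t=0$.

For a weight vector $y$ of an integrable $\mathfrak{sl}_2$-module, $E^{\max}y$ and $F^{\max}y$ are the highest and lowest vectors of the same simple submodule. Hence $F_i^{\max}y$ is proportional to $\dot\sigma_iE_i^{\max}y$. By Proposition~\ref{prop:crystal} and induction,
\begin{equation}\label{eq:prop}
L_{\lambda\st t}\ \text{ is proportional to }\ \dot\tau_t\,y_t .
\end{equation}

Let $y=y_{NM}$. By \eqref{eq:inv}, $X_{sr}^jy=0$ for $s<r$ and $1\leq j\leq N$. Let $z_1,\ldots,z_N$ be the actions of $z$ on the factors of $V^{\otimes N}$. Each of them is a root of the polynomial $\prod_k(Z-z_k)$, so on $\Lambda_N$ we have
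\[
X_{sr}^{j+N}=\sum_{k=1}^N(-1)^{k-1}e_k(z_1,\ldots,z_N)\,X_{sr}^{j+N-k}.
\]
It follows that $X_{sr}^jy=0$ for all $j\geq1$. Thus $X_ty=0$ for all $t$, and $y_t=y$ for $t\geq NM$. Since $X_t=\dot\tau^NX_{t+NM}\dot\tau^{-N}$, statement (1) follows from \eqref{eq:prop}.

For $k\geq N$ we also get $L_{\lambda\st{kM}}=\pm\dot\tau^{k-N}L_\mu$, because both sides are primitive vectors of the lattice spanned by the Schur functions. The operator $\dot\tau$ acts through $v_x\mapsto\pm v_{\tau(x)}$, with a sign depending only on the runner of $x$. So it preserves $p$-quotients, and on each block it preserves $q$ up to a global sign. It increases by $2$ the excess of each runner over the next one. Hence $\lambda\st{kM}$ lies in a Rouquier block for large $k$. Lemma~\ref{lem:rock} then shows that its quotient is independent of $k$, and gives (2).

For such $k$, the element $q(y)$ is proportional to $q(L_{\lambda\st{kM}})$, which involves $\prod_rs_{\lambda[r]}(Y_r)$. As $y\in\Lambda_N$ has degree at most $|\lambda|$, we obtain $l(\lambda[r])\leq N$ and $p\sum_r|\lambda[r]|\leq|\lambda|$. Finally, each step creates at most one row. So $\mu$ and its core $\gamma$ have $O(N)$ rows. All hook-lengths of a $p$-core $\gamma$ are less than $p\,l(\gamma)$, hence $|\gamma|=O(N^2)$. Therefore $p\sum_r|\lambda[r]|=|\mu|-|\gamma|\geq|\lambda|-CN^2$.
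\end{proof}

\subsection{An exact formula}
Let $H(u)=\sum_kH_ku^k$, with $H_0=1$ and $H_k=0$ for $k<0$. Let $g(z)$ be the matrix of size $p$ with entries $g_{sr}(z)=\sum_{j\geq0}H_{pj+s-r}z^j$, and let $\Delta_r(z)$ be its leading principal minor of size $r$. For $1\leq r\leq p$ define
\[
H^{[r]}(z)=\Delta_r\big((-1)^{r-1}z\big).
\]

\begin{proposition}\label{prop:exact}
Let $y$ lie in a block with core $\gamma$. Suppose that $X_{sr}^jy=0$ for all $s<r$ and $j\geq1$, and that $q(y)=\Omega(\kappa)$. Then
\[
\rho_H(s_\gamma^\perp y)=\prod_{r<p}\rho_{H^{[r]}}(L_{\kappa^r}).
\]
\end{proposition}

\begin{proof}
Take $N$ such that $y\in\Lambda_N$. The matrix $g$ acts on $V$ by $v_x\mapsto\sum_kH_kv_{x-k}$. By the Jacobi--Trudi formula, $\rho_H(s_\gamma^\perp y)$ is the coefficient of $s_\gamma$ in $(\bigwedge^Ng)y$.

The matrix $g(0)$ is lower unitriangular. So $g=g_-g_0g_+$, where $g_-$ is lower unitriangular, $g_0=\operatorname{diag}(\Delta_r/\Delta_{r-1})$ with $\Delta_0=1$, and $g_+$ is upper unitriangular with $g_+(0)=1$. The logarithm of $g_+$ acts as a combination of the $X_{sr}^j$ with $s<r$ and $j\geq1$, so $g_+$ fixes $y$. The factor $g_0$ preserves the number of beads on each runner. Every non-identity term of $\bigwedge^Ng_-$ strictly increases the sum of the runner numbers of the beads, so $g_-$ does not change the coefficient of $s_\gamma$.

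We are left with the coefficient of $s_\gamma$ in $(\bigwedge^Ng_0)y$. By the Jacobi--Trudi formula on each runner, it is obtained from $q(y)$ by applying $\rho_{\Delta_r/\Delta_{r-1}}$ to the alphabet $Y_r$, for all $r$. This applies $\rho_{\Delta_r}$ to $Y_1+\cdots+Y_r$. The signs in $\Omega(\kappa)$ replace $\Delta_r$ by $H^{[r]}$.
\end{proof}

We have $u^{s-r}g_{sr}(u^p)=\frac1p\sum_{\zeta^p=1}\zeta^{r-s}H(\zeta u)$. The Cauchy--Binet formula then gives
\begin{equation}\label{eq:binet}
H^{[r]}(z)=\sum_A\pi_A\prod_{u\in A}H(u),\qquad
\pi_A=p^{-r}\prod_{\{u,u'\}\subseteq A}\Big|1-\frac{u}{u'}\Big|^2 .
\end{equation}
Here $A$ runs over the sets of $r$ distinct $p$-th roots of $(-1)^{r-1}z$, and the last product is over two-element subsets. Taking $H=1$ shows that $\sum_A\pi_A=1$.

If $H=\prod_j(1+\beta_ju)$, then $H^{[p]}=\prod_j(1+\beta_j^pz)$. So Steinberg's tensor product theorem (\cite[II.3.17]{Jan}) gives, for such $H$ and every partition $\lambda$,
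\begin{equation}\label{eq:steinberg}
\rho_H(L_\lambda)=\rho_H(L_{\lambda^\circ})\,\rho_{H^{[p]}}(L_{\lambda[p]}).
\end{equation}

We now iterate. Put $H_\emptyset=e^u$ and $H_{wr}=H_w^{[r]}$, and write $\rho_w$ for $\rho_{H_w}$. For a word $w$ of length $d$, put
\[
\theta_w=p^d,\qquad c_w=\prod_{j=1}^d[w_j]_{p^j},\qquad\text{where }\ [r]_k=\frac{\sin(\pi r/k)}{\sin(\pi/k)} .
\]
Note that $1\leq c_w\leq\theta_w$. The following lemma is proved in Appendix~\ref{app}.

\begin{lemma}\label{lem:zeros}
Let $w$ be a non-empty word, $\theta=\theta_w$ and $c=c_w$. Then $H_w=\prod_{j\geq1}(1+\beta_ju)$ with $\beta_1\geq\beta_2\geq\cdots>0$. Let $\nu(y)$ be the number of $j$ such that $\beta_j\geq y^{-\theta}$. Then
\begin{enumerate}
\item $\rho_w(h_k)\leq\big(ec/(\theta k)\big)^{\theta k}$ for all $k\geq1$;
\item $\nu(y)\geq y/(100\,\theta)$ for $y\geq C\theta^6$;
\item if $\theta\geq12$, then $\beta_1\cdots\beta_k\geq\big(ec/(\theta k)\big)^{\theta k}\exp(-12k-C\theta^6)$ for all $k\geq1$.
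\end{enumerate}
\end{lemma}

Part (1) clearly holds for the empty word as well.

\subsection{Proof of the main result}
Let $\lambda$ be a $p$-regular partition of $n$. We may assume that $n$ is large. Let $N$ be the least multiple of $p$ with $N\geq l(\lambda)$. Since $\lambda$ is $p$-regular, $N^2=O(n)$. Put $Q=2+n/N^2$.

Let $\Theta=p^D$ be a parameter, to be chosen at the end, with $12\leq\Theta\leq Cn^{1/20}$. We only consider words of length at most $D+1$. The symbol $\Err$ stands for any quantity which is
\[
O\big(\Theta^{B}N^2\log Q\big)
\]
for some absolute constant $B$. For a homogeneous element $f\geq0$ of $\Lambda$, define
\[
V_w(f)=\log\rho_w(f)+\theta_w\deg(f)\log\sqrt n .
\]
This is additive on products and increasing in $f$. The normalization is chosen so that adding or removing $O(N^2)$ nodes, in $O(N)$ steps, is negligible.

\begin{lemma}\label{lem:small}
Let $\alpha$ be a composition of $k=O(N^2)$ with $K=O(N)$ parts.
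\begin{enumerate}
\item We have $V_w(h_\alpha)\leq\Err$.
\item Let $A$ be an operator with $0\leq A\leq e_\alpha^\perp$ and $A\leq\frac{(CN)^k}{k!}(e_1^\perp)^k$. If $\mu$ is $p$-regular of size $O(n)$, then $V_w(AL_\mu)\leq V_w(L_\mu)+\Err$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume $k>0$. Put $\theta=\theta_w$, and note that $k\log(CN\sqrt n/k)\leq O(N^2\log Q)$. By Lemma~\ref{lem:zeros}(1) and concavity,
\[
V_w(h_\alpha)\leq\theta\sum_j\alpha_j\log\frac{e\sqrt n}{\alpha_j}\leq\theta k\log\frac{eK\sqrt n}{k},
\]
which proves (1).

If $w$ is empty, then $\rho_w(e_1^\perp f)=\deg(f)\rho_w(f)$ for homogeneous $f$. So the second bound on $A$ gives $V_w(AL_\mu)-V_w(L_\mu)\leq k\log(CN\sqrt n/k)$, as required.

Suppose that $w$ is not empty. Let $\chi=\operatorname{ch}L(\mu')$, $y_0=n/N$ and $x=y_0^{-\theta}$. Our assumption on $\Theta$ ensures that $y_0\geq C\theta^6$. Let $\beta'$ be the decreasing sequence obtained by inserting $K$ copies of $x$ into $\beta=(\beta_j)$. Expanding $\chi$ in the $K$ new variables gives
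\[
x^k\rho_w(e_\alpha^\perp L_\mu)\leq\chi(\beta').
\]
The function $\chi$ is symmetric with non-negative coefficients. So, at any decreasing positive sequence $b$, the numbers $\partial\log\chi/\partial\log b_j$ are non-negative and decrease with $j$. Their sum is $|\mu|$, hence the $j$-th one is at most $|\mu|/j$. We integrate along the segment from $\log\beta$ to $\log\beta'$, first with finitely many variables and then passing to the limit. This gives
\[
\log\frac{\chi(\beta')}{\chi(\beta)}\leq|\mu|\sum_j\frac1j\log\frac{\beta'_j}{\beta_j}
=|\mu|\,\theta\int_{y_0}^\infty\ \sum_{j:\ \beta_j<y^{-\theta}\leq\beta'_j}\frac1j\ \frac{dy}{y}.
\]
The inner sum has at most $K$ terms, all with $j>\nu(y)$. By Lemma~\ref{lem:zeros}(2), the right-hand side is at most $100\,\theta^2K|\mu|/y_0=O(\theta^2N^2)$. Since $\chi(\beta)=\rho_w(L_\mu)$, we conclude that
\[
V_w(AL_\mu)-V_w(L_\mu)\leq\theta k\log(\sqrt n/N)+O(\theta^2N^2)\leq\Err.\qedhere
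\]
\end{proof}

In the next two lemmas, $\kappa$ is any partition with $|\kappa|\leq n$ and $l(\kappa)\leq N$. By Proposition~\ref{prop:stable}(3), the partitions $\kappa[r]$ have the same two properties.

\begin{lemma}\label{lem:rec}
Let $|w|\leq D$. If $w$ is empty, assume that $\kappa$ is $p$-regular and omit the term $r=p$ below. Then
\[
V_w(L_\kappa)=\sum_{r=1}^pV_{wr}(L_{\kappa[r]})+\Err.
\]
\end{lemma}

\begin{proof}
By \eqref{eq:steinberg} we may assume that $\kappa$ is $p$-regular. Let $K=NM$ and $\mu=\kappa\st K$, and let $\alpha_t$ be the number of nodes added at step $t\leq K$. All the partitions involved have $O(N)$ rows, so $k=\sum_t\alpha_t=O(N^2)$. Put $A=E_{i_1}^{(\alpha_1)}\cdots E_{i_K}^{(\alpha_K)}$. By Proposition~\ref{prop:crystal} and \eqref{eq:pieri},
\[
L_\mu\leq h_\alpha L_\kappa\qquad\text{and}\qquad L_\kappa\leq AL_\mu.
\]
Since $\prod_t\alpha_t!\geq k!/K^k$, the operator $A$ satisfies the hypotheses of Lemma~\ref{lem:small}. Hence $V_w(L_\kappa)=V_w(L_\mu)+\Err$.

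Let $\gamma$ be the core of $\mu$. Propositions~\ref{prop:stable} and~\ref{prop:exact} give
\[
\rho_w(s_\gamma^\perp L_\mu)=\pm\prod_{r<p}\rho_{wr}(L_{\kappa[r]}).
\]
The product is positive by Lemma~\ref{lem:zeros}, and the left-hand side is non-negative. So the sign is $+$ and $s_\gamma^\perp L_\mu\neq0$. As this element has degree $p\sum_r|\kappa[r]|$, we get $V_w(s_\gamma^\perp L_\mu)=\sum_{r<p}V_{wr}(L_{\kappa[r]})$.

All hook-lengths of $\gamma$ are $O(N)$. Hence $\gamma$ has $O(N)$ rows and columns, and $f^\gamma\geq|\gamma|!/(CN)^{|\gamma|}$. By Lemma~\ref{lem:core}, we can apply Lemma~\ref{lem:small}(2) to the operator $s_\gamma^\perp$, and we also have $L_\mu\leq h_\gamma\cdot s_\gamma^\perp L_\mu$. Therefore $V_w(L_\mu)=V_w(s_\gamma^\perp L_\mu)+\Err$.
\end{proof}

Put
\[
S(\kappa)=\sum_j\kappa_j\log\frac{e\sqrt n}{\kappa_j},\qquad
W_w(\kappa)=V_w(L_\kappa)-\theta_wS(\kappa)-\theta_w|\kappa|\log\frac{c_w}{\theta_w}.
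\]
The next lemma says that, for a long word, only the highest weight of a simple module matters.

\begin{lemma}\label{lem:deep}
If $\theta_w\geq12$, then $W_w(\kappa)=O(|\kappa|)+\Err$.
\end{lemma}

\begin{proof}
The module $L(\kappa')$ has the weight $\kappa'$, and $L_\kappa\leq s_\kappa\leq h_\kappa$. Hence
\[
\prod_j(\beta_1\cdots\beta_{\kappa_j})\leq\rho_w(L_\kappa)\leq\prod_j\rho_w(h_{\kappa_j}).
\]
Parts (1) and (3) of Lemma~\ref{lem:zeros} give $-12|\kappa|-CN\theta_w^6\leq W_w(\kappa)\leq0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Define
\[
R(\kappa)=p\sum_{r=1}^p\Big(S(\kappa[r])+|\kappa[r]|\log\frac rp\Big)-S(\kappa).
\]
We have $|\kappa|=p\sum_r|\kappa[r]|+O(N^2)$ and $c_{wr}=c_w[r]_{\theta_{wr}}$. So Lemma~\ref{lem:rec} can be rewritten as
\begin{equation}\label{eq:W}
W_w(\kappa)=\sum_rW_{wr}(\kappa[r])-\sum_r\theta_{wr}|\kappa[r]|\log\frac{r}{[r]_{\theta_{wr}}}+\theta_wR(\kappa)+\Err .
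\end{equation}
Note that $\log(r/[r]_{\theta_{wr}})=O(\theta_w^{-2})$.

The number $R(\kappa)$ does not depend on $w$. We can therefore estimate it by applying \eqref{eq:W} to any word of length $D$. Together with Lemma~\ref{lem:deep}, this gives
\[
R(\kappa)=O(|\kappa|/\Theta)+\Err.
\]
Now add up the equalities \eqref{eq:W} for $\kappa=\lambda[w]$, over all words $w$ of length less than $D$. There are at most $\Theta$ such words. By \eqref{eq:mass}:
\begin{itemize}
\item the terms $\theta_wR(\lambda[w])$ contribute $O(Dn/\Theta)+\Err$;
\item the terms $W_w(\lambda[w])$ with $|w|=D$ contribute $O(n/\Theta)+\Err$, by Lemma~\ref{lem:deep};
\item the terms of \eqref{eq:delta} with $d>D$ add up to $O(n/\Theta^2)$.
\end{itemize}
Hence
\begin{equation}\label{eq:top}
W_\emptyset(\lambda)=-\delta_p(\lambda)+O(Dn/\Theta)+\Err.
\end{equation}

The product of the hook-lengths in row $j$ of $\lambda$ lies between $\lambda_j!$ and $\lambda_j!\binom{\lambda_j+N}{N}$. Moreover $\prod_j\binom{\lambda_j+N}{N}\leq\binom{n+N^2}{N^2}$. So the hook-length formula and Stirling's formula give
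\[
\log\frac{n^{n/2}f^\lambda}{n!}=S(\lambda)+O(N^2\log Q).
\]
Thus $W_\emptyset(\lambda)=\log\dim D^\lambda-\log f^\lambda+\Err$.

Let $B\geq1$ be an absolute constant which is valid for the error terms here and in \eqref{eq:top}. Take for $\Theta$ the least power of $p$ which is at least $\max(12,Q^{1/(20B)})$. Since $N^2=O(n/Q)$, the total error is $O(nQ^{-1/(40B)})$. As $N\leq p\,l(\lambda)$, the theorem holds with $a=1/(40B)$.
\end{proof}

\section{From the dimension formula to all irreducible modules}\label{sec:all}

The modules $D^\lambda$ and $D^{m(\lambda)}$ have the same dimension and the same restriction to $A_n$. So we lose nothing by assuming that $\lambda_1\geq m(\lambda)_1$.

\begin{theorem}\label{th:all}
Let $\lambda\neq(n)$ run through a sequence of $p$-regular partitions of $n$, with $n\to\infty$ and $\lambda_1\geq m(\lambda)_1$. Let $D$ be $D^\lambda$, or an irreducible constituent of its restriction to $A_n$.
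\begin{enumerate}
\item If $\lambda_1/n\to1$, then $\log\dim D\sim\log f^\lambda$.
\item If $\limsup\lambda_1/n<1$, then $\log\dim D\sim\log f^\lambda-\delta_p(\lambda)$.
\item If $\dim D=(n!)^{o(1)}$, then $\dim D=f^\lambda e^{-\delta_p(\lambda)+o(n)}$.
\end{enumerate}
\end{theorem}

Every sequence has a subsequence of type (1) or (2). For the proof we need two simple lower bounds.

\begin{lemma}\label{lem:ladder}
Let $\lambda$ be a $p$-regular partition of $n$. Then $\dim D^\lambda\geq p^{-n}\prod_jj^{\lambda_j}$. If $k=n-\lambda_1$ satisfies $1\leq k\leq n/8$, then
\[
\dim D^\lambda\geq\Big(\frac{n}{4pk}\Big)^k\prod_jj^{\lambda_{j+1}}.
\]
\end{lemma}

\begin{proof}
We use Kleshchev's branching rule (\cite[Theorem 11.2.7]{Kl}). Let $x$ be a normal node of a $p$-regular partition $\mu$ such that $\mu\setminus x$ is $p$-regular. Then the multiplicity of $D^{\mu\setminus x}$ in the restriction of $D^\mu$ is the number of normal nodes of the same residue which lie weakly above $x$.

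Given $\mu\neq\emptyset$, let $x=(j,b)$ be the lowest of the nodes of $\mu$ at which $j+(p-1)b$ is maximal. Since $\mu$ is $p$-regular, it contains the nodes $(j-t(p-1),b+t)$ for $0\leq t<j/(p-1)$. They are removable and have the same residue $i$, and $\mu\setminus x$ is $p$-regular. At an addable node in a row above $x$, the same linear form exceeds its maximum by a number between $1$ and $p-1$, so this node does not have residue $i$. Hence $x$ is normal, and the multiplicity is at least $j/p$. Removing all nodes in this way gives the first bound.

For the second bound, remove the nodes of $(\lambda_2,\lambda_3,\ldots)$ in the same way, while shortening the first row from $n-k$ to $k+1$. The last node of the first row is always normal. The estimate above remains valid for a node $x$ below the first row, provided that the addable node of the first row has a residue different from that of $x$. This holds for at least one of any two consecutive lengths of the first row. These lengths contain at least $n/4$ disjoint consecutive pairs. Choose $k$ of the pairs, and remove one lower node during each of them. There are at least $(n/4k)^k$ choices. They give distinct chains of partitions, each contributing at least $p^{-k}\prod_jj^{\lambda_{j+1}}$ to $\dim D^\lambda$.
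\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:all}]
The dimension of $D$ is that of $D^\lambda$ or half of it, and the bounds below show that $\dim D^\lambda\to\infty$. So we may take $D=D^\lambda$.

(1) Let $k=n-\lambda_1$ and $\eta>0$. Apply the multinomial theorem to the numbers $j^{-1-\eta}/\zeta(1+\eta)$, whose sum is $1$. We obtain
\[
f^\lambda\leq\binom nk\frac{k!}{\prod_j\lambda_{j+1}!}\leq\Big(\frac{en\,\zeta(1+\eta)}{k}\Big)^k\prod_jj^{(1+\eta)\lambda_{j+1}}.
\]
By Lemma~\ref{lem:ladder}, for large $n$ we have $\log f^\lambda\leq(1+\eta)\log\dim D+C_\eta k$, with $C_\eta$ depending only on $p$ and $\eta$. The same lemma shows that $k=o(\log\dim D)$. Since $\dim D\leq f^\lambda$ and $\eta$ is arbitrary, (1) follows.

(2) and (3). By passing to subsequences, we may assume that $l(\lambda)^2/n$ either tends to $0$ or is bounded away from $0$.

In the first case, the error in Theorem~\ref{th:main} is $o(n)$, which gives (3). It also gives (2), because $\dim D^\lambda\geq2^{(n-\max(\lambda_1,m(\lambda)_1))/2}$ for $n\geq5$ (\cite[Theorem 5.1]{GLT}).

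In the second case, $p$-regularity gives $\lambda_j\geq l(\lambda)/(2p)$ for $j\leq l(\lambda)/2$. By Lemma~\ref{lem:ladder}, $\log\dim D$ is then at least a positive multiple of $n\log n$. This excludes the hypothesis of (3), and (2) holds because the error in Theorem~\ref{th:main} is $O(n)$.
\end{proof}

\appendix
\section{}\label{app}

We prove Lemma~\ref{lem:zeros}. Let $d=|w|$, and put $G(y)=H_w(y^\theta)$ for $y\geq0$.

\medskip
\noindent\textbf{The product expansion.}
By \eqref{eq:binet}, $H_w$ is an entire function and $|H_w(u)|\leq\exp(\theta|u|^{1/\theta})$. We argue by induction on $d$, and write $w=w'r$. We claim that $\rho_w(L_\kappa)\geq0$ for every partition $\kappa$. If $r=p$, this follows from \eqref{eq:steinberg}. If $r<p$, choose $\mu$ in a Rouquier block, with core $\gamma$, such that $\mu^{(r)}=\kappa$ and all other components are empty. Lemma~\ref{lem:rock} and Proposition~\ref{prop:exact} give $\rho_w(L_\kappa)=\rho_{w'}(s_\gamma^\perp L_\mu)\geq0$.

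So $\rho_w$ is non-negative on all skew Schur functions, that is, the coefficients of $H_w$ form a totally positive sequence. By \cite{AESW}, such a series has the form $e^{bu}\prod_j(1+\beta_ju)/(1-\alpha_ju)$ with non-negative parameters. Since $H_w$ is entire of order less than $1$, we have $b=0$ and $\alpha_j=0$ for all $j$.

\medskip
\noindent\textbf{The growth of $G$.}
We claim that
\begin{equation}\label{eq:growth}
cy-C\theta^6\leq\log G(y)\leq cy\qquad(y\geq0).
\end{equation}
Let $0\leq j\leq d$ and $|\phi|\leq\pi$. Applying \eqref{eq:binet} repeatedly, we write
\[
H_{w_1\cdots w_j}\big(y^{p^j}e^{\mathrm i\phi}\big)=\sum_T\pi_T\,e^{y\xi_T}.
\]
Here $T$ runs over the trees of successive choices of the sets $A$. The weight $\pi_T$ is the product of the corresponding $\pi_A$, so that $\sum_T\pi_T=1$. The number $y\xi_T$ is the sum of the leaves of $T$.

We show by induction on $j$ that
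\[
\max_T\operatorname{Re}\xi_T=c_{w_1\cdots w_j}\cos(\phi/p^j).
\]
This is clear for $j=0$. Let $j\geq1$ and $r=w_j$. Among the $p$-th roots of $(-1)^{r-1}e^{\mathrm i\phi}$, consider those with arguments
\[
\frac{\phi+\pi(r-1-2t)}{p},\qquad0\leq t<r.
\]
These arguments are at most $(\pi(r-1)+|\phi|)/p$ in absolute value. The principal arguments of the other roots are at least $(\pi(r+1)-|\phi|)/p$ in absolute value. By induction, these $r$ roots are an optimal choice of $A$. Summing the corresponding cosines gives $c_{w_1\cdots w_{j-1}}[r]_{p^j}\cos(\phi/p^j)$, as required.

Taking $j=d$ and $\phi=0$ proves the upper bound in \eqref{eq:growth}. For the lower bound, let $T_0$ be the tree in which the above choice is always made. Then $\xi_{T_0}=c$, by symmetry. Also $\pi_{T_0}\geq e^{-C\theta}$, since $T_0$ involves at most $\theta$ choices. In $T_0$, the quantity $\pi-|\phi|$ is divided by at most $p$ from one generation to the next, so it is always at least $\pi/\theta$.

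Let $T\neq T_0$, and consider a vertex nearest to the root at which the two trees make different choices. There, an argument of absolute value at most $(\pi r-\pi/\theta)/p$ is replaced by one of absolute value at least $(\pi r+\pi/\theta)/p$. For $0\leq x\leq x'\leq\pi$ we have $\cos x-\cos x'\geq2\sin^2((x'-x)/2)$. Hence $\operatorname{Re}\xi_T\leq c-\theta^{-4}$, and
\[
G(y)\geq e^{cy}\big(e^{-C\theta}-e^{-y/\theta^4}\big).
\]
This proves the lower bound for $y\geq(C+1)\theta^5$. For smaller $y$, it follows from $G(y)\geq1$ and $c\leq\theta$. In particular, infinitely many $\beta_j$ are non-zero.

\medskip
\noindent\textbf{The three estimates.}
We have $\rho_w(h_k)\leq G(y)/y^{\theta k}$ for all $y>0$. Taking $y=\theta k/c$ gives (1).

Put $y_j=\beta_j^{-1/\theta}$. Then $G(y)=\prod_j(1+(y/y_j)^\theta)$, and $\nu(y)$ counts the $y_j\leq y$. By \eqref{eq:growth}, $\theta\nu(y)\leq\log G(ey)\leq ecy$. Hence
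\begin{equation}\label{eq:tail}
\sum_j\min\big(1,(y/y_j)^2\big)=2y^2\int_y^\infty\frac{\nu(x)}{x^3}\,dx\leq\frac{6cy}{\theta}.
\end{equation}
Using \eqref{eq:growth}, then \eqref{eq:tail} at the point $24y$, and $\theta\geq2$, we obtain
\[
cy-C\theta^6\leq\log\frac{G(2y)}{G(y)}\leq\theta\nu(24y)+\sum_{y_j>24y}\Big(\frac{2y}{y_j}\Big)^2\leq\theta\nu(24y)+\frac{cy}{2}.
\]
Since $c\geq1$, this gives (2).

Finally, \eqref{eq:growth} and \eqref{eq:tail} at the point $y=y_k$ give
\[
cy-C\theta^6\leq\log G(y)\leq\theta\sum_{j\leq k}\log\frac{y}{y_j}+\frac{6cy}{\theta}.
\]
Put $c'=c(1-6/\theta)$, which is positive for $\theta\geq12$. Then
\[
\log(\beta_1\cdots\beta_k)\geq c'y-\theta k\log y-C\theta^6\geq\theta k\log\frac{ec'}{\theta k}-C\theta^6.
\]
As $\theta\log(1-6/\theta)\geq-12$, this proves (3).\qed

\end{document}
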